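\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\K{\mathbb K}
\def\Qb{\overline{\mathbb Q}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cR{\mathcal R}

\begin{document}

\title[Return sets in positive characteristic]{On return sets of self-maps of semiabelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37P55, Secondary 11D61, 11J68}

\begin{abstract}
Given a regular self-map $\Phi$ of a semiabelian variety over a field of characteristic $p$, a point $\alpha$ and a subvariety $V$, we show that the set of $n$ with $\Phi^n(\alpha)\in V$ is a finite union of arithmetic progressions and sets of the form
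$$\{R(p^{t_1},\ldots,p^{t_r}):~t_1,\ldots,t_r\in\N\},\qquad R\in\Q[T_1,\ldots,T_r].$$
This settles the dynamical Mordell--Lang problem for semiabelian varieties in positive characteristic, which was open already for tori. The main step is to parametrise the solutions of $P(\lambda^{k_1},\ldots,\lambda^{k_m},y)=0$ with $y$ in a number field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up}
Let $G$ be a semiabelian variety over a field $\K$, let $\Phi:G\to G$ be a regular map, let $\alpha\in G(\K)$ and let $V\subseteq G$ be a closed subvariety. The dynamical Mordell--Lang problem (see~\cite{BGT}) asks for the shape of the \emph{return set}
\begin{equation}\label{eq:return}
\cN=\{n\in\N:~\Phi^n(\alpha)\in V\}.
\end{equation}
In characteristic zero it is a finite union of arithmetic progressions. In characteristic $p$ other sets appear. For example, over $\F_p(t)$ the orbit of $(1,1)$ under $(x,y)\mapsto(tx,(1-t)y)$ meets the line $x+y=1$ exactly when $n$ is a power of $p$.

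Following work of Derksen~\cite{Der}, Ghioca and Scanlon conjectured that it is enough to add the \emph{$p$-sets}, which consist of the numbers $\sum c_ip^{a_it_i}$ with $t_i\in\N$. Corvaja, Ghioca, Scanlon and Zannier~\cite{CGSZ} reduced the problem, for $G$ defined over a finite field, to polynomial-exponential equations. They solved it for tori in some cases, including $\dim V\le 2$. Xie and Yang~\cite{XY1} treated translations and disproved the conjecture. They then showed in~\cite[Section~5.2]{XY2} that $p$-sets do not suffice even for tori, contrary to the conditional statement~\cite[Theorem~1.6]{CGSZ}.

For arbitrary $\Phi$ and $V$, with $G$ defined over a finite field, Ghioca, Ostafe, Saleh and Shparlinski~\cite{GOSS1} bounded the number of returns $n\le N$ outside finitely many progressions by a power of $\log N$. In~\cite{GOSS2} they counted solutions of the underlying equation
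\begin{equation}\label{eq:Qn}
Q(n)=\sum_{i=1}^m c_i\lambda^{k_i},
\end{equation}
where $Q$ is a polynomial. Most recently, Gao and Yang~\cite{GaYa} have found conditions on $\Phi$ under which only progressions occur. They regard a complete solution of the relevant equations as seemingly out of reach.

Here we determine the shape of these solution sets, and hence that of~\eqref{eq:return}, with no condition on $G$, $\Phi$ or $V$.

\subsection{Notation}
We write $\N=\{0,1,\ldots\}$, and we regard a single integer as an arithmetic progression. The notations $A=O(B)$ and $A\ll B$ both mean $|A|\le cB$ for a constant $c$. For a vector $k$ we put $|k|=\sum|k_i|$ and $\lambda^k=(\lambda^{k_1},\lambda^{k_2},\ldots)$.

At a place $v$ of a number field $\Omega$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $w_v=[\Omega_v:\Q_v]/[\Omega:\Q]$. For a finite tuple $a$ we put $|a|_v=\max|a_i|_v$ and
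$$h(a)=\sum_v w_v\log^+|a|_v.$$
For a polynomial, these symbols refer to its tuple of coefficients.

\subsection{New results}
A \emph{polynomial $p$-set} is a subset of $\N$ of the form
$$\{R(p^{t_1},\ldots,p^{t_r}):~t_1,\ldots,t_r\in\N\},\qquad R\in\Q[T_1,\ldots,T_r].$$
The $p$-sets correspond to $R=\sum c_iT_i^{a_i}$.

\begin{theorem}\label{thm:DML}
Let $\K$ be any field of characteristic $p>0$. Then the return set~\eqref{eq:return} is a finite union of arithmetic progressions and polynomial $p$-sets. If $G$ is an abelian variety with no supersingular elliptic isogeny factor over $\overline\K$, then arithmetic progressions suffice.
\end{theorem}

In particular, the upper bound of~\cite{GOSS1} can be replaced by an asymptotic formula.

\begin{cor}\label{cor:count}
Suppose that $\cN$ is non-empty and contains no infinite arithmetic progression. Then there are $c>0$ and $r\in\N$ such that
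$$\#\{n\in\cN:~n\le N\}=c(\log N)^r+O\left((\log N)^{r-1}\right).$$
\end{cor}

We note that $\cN$ contains no infinite progression whenever the orbit of $\alpha$ is Zariski dense and $V\ne G$.

We derive Theorem~\ref{thm:DML} from the following result.

\begin{theorem}\label{thm:system}
Let $\lambda_1,\ldots,\lambda_s$ be algebraic numbers such that, for each $j$, all complex conjugates of $\lambda_j$ have the same absolute value, which is a positive rational power of $p$. Let $c_{ij}\in\Qb$, and let $z_1,\ldots,z_s$ be linear recurrence sequences in $\Qb$. Then the set of $n\in\N$ for which the system
\begin{equation}\label{eq:system}
z_j(n)=\sum_{i=1}^m c_{ij}\lambda_j^{k_i},\qquad j=1,\ldots,s,
\end{equation}
has a solution $k\in\N^m$ is a finite union of arithmetic progressions and polynomial $p$-sets. If no $\lambda_j^e$ with an integer $e\ge1$ is rational, then arithmetic progressions suffice.
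\end{theorem}

The Diophantine input is the next theorem, which covers~\eqref{eq:Qn} when its data are algebraic. For an integer $m\times r$ matrix $B$, we denote by $T^B$ the vector with coordinates $\prod_j T_j^{B_{ij}}$.

\begin{theorem}\label{thm:cover}
Let $K$ be a number field, let $\lambda\in K^*$ not be a root of unity, and let $P\in K[X_1^{\pm1},\ldots,X_m^{\pm1}][Y]$ be monic in $Y$. There are finitely many triples $(a,B,R)$, with $a\in\Z^m$, an integer $m\times r$ matrix $B$ and $R\in\Qb[T_1^{\pm1},\ldots,T_r^{\pm1}]$, where $r\ge 0$ depends on the triple, such that
$$P(\lambda^aT^B,R(T))=0$$
and every solution $(k,y)\in\Z^m\times K$ of $P(\lambda^k,y)=0$ has the form
$$k=a+Bt,\qquad y=R(\lambda^t),\qquad t\in\Z^r,$$
for one of these triples.
\end{theorem}

For $m=1$ this is essentially a result of D\`ebes~\cite{Deb}. Corvaja and Zannier~\cite{CZ05,CZ13} used power series expansions and the Subspace Theorem to treat exponents of comparable size, and sums with few terms. A function field analogue is due to Fuchs, Mantova and Zannier~\cite{FMZ}. The non-density statement behind Theorem~\ref{thm:cover} is predicted by Vojta's height inequality, a proof of which has recently been announced by OpenAI (see~\cite[Theorem~2.2]{Cond} for the statement). Our proof does not use that inequality.

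The difficulty lies in exponents of very different sizes. If $y^2=1+u_1+u_2$ with $u_2$ much smaller than $u_1$, then the expansion of $y$ in $u_2$ has coefficients in the varying field $\Q(\sqrt{1+u_1})$. Roth's method uses $M$ solutions at once, and so it loses a factor $2^M$ from the compositum of these fields. We recover this factor by using $u_1$ twice: as a constant of small height in the equation for $y$, and as a variable on the additional curve $\theta^2=1+u_1$. The auxiliary function is of the kind used by Sprind\v zuk~\cite{Spr} and Bombieri~\cite{Bom} for specialisations in one variable, and its non-vanishing comes from Faltings' Product Theorem.

\section{Bounds of heights}

\subsection{Standard tools}
We often use the following facts without comment, see~\cite[Chapter~1]{BG}. If the entries of $b$ are polynomials of degree at most $D$ in the entries of $a$, each with integer coefficients whose absolute values have sum at most $L$, then $h(b)\le Dh(a)+\log L$. A root of a non-zero polynomial $F$ has height at most $h(F)+\log2$. A monic factor of a polynomial $F$ of bounded degree has height at most $h(F)+O(1)$.

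We need Siegel's lemma in the form of Bombieri and Vaaler, see~\cite[Section~2.9]{BG}.

\begin{lemma}\label{lem:Siegel}
A system of at most $n/2$ homogeneous linear equations in $n$ unknowns over a number field $\Omega$, whose tuple of coefficients has height at most $H$, has a non-zero solution in $\Omega^n$ of height at most $H+\log n+C(\Omega)$.
\end{lemma}

We also need the arithmetic Product Theorem of Faltings, see the Corollary to Theorems~1 and~2 of Evertse~\cite{Ev95}. That result gives a proper product subvariety of controlled degree and height. We state it after replacing a proper factor, by means of its Chow form, with a hypersurface containing it.

\begin{lemma}\label{lem:product}
Let $U_1,\ldots,U_J$, $J\ge2$, be blocks of variables, and let $0<\varepsilon\le1$. There is a constant $C$, depending only on $\varepsilon$ and the sizes of the blocks, with the following property. Let $d_1,\ldots,d_J$ be positive integers with $d_b\ge Cd_{b+1}$, and let $\Psi\ne0$ be a polynomial over $\Qb$ of degree at most $d_b$ in $U_b$. Suppose that at an algebraic point $u=(u_1,\ldots,u_J)$ we have
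$$\partial^\mu\Psi(u)=0\qquad\text{whenever}\qquad\sum_{b=1}^J|\mu_b|/d_b\le\varepsilon.$$
Then for some $b$ there is a non-zero $F\in\Qb[U_b]$ with
$$F(u_b)=0,\qquad\deg F\le C,\qquad h(F)\le C\,\frac{d_1+\cdots+d_J+h(\Psi)}{d_b}.$$
\end{lemma}

\subsection{Algebraic power series}
Let $\F$ be a field of characteristic zero and $U=(U_1,\ldots,U_r)$. A polynomial $P\in\F[U][Y]$ is \emph{quasi-ordinary} if it is monic in $Y$ and its discriminant is a monomial times a polynomial which does not vanish at $U=0$. Monic factors inherit this property. The Abhyankar--Jung theorem~\cite[Theorem~1.1]{PR} states that if $\F$ is algebraically closed, then all roots of such a $P$ lie in $\F[[U_1^{1/D},\ldots,U_r^{1/D}]]$ for some $D\ge1$.

We use the following version of Eisenstein's theorem.

\begin{lemma}\label{lem:Eis}
Let $f\in\F[[U]]$ be a root of a quasi-ordinary $P\in\F[U][Y]$. Then the coefficients of $f$ lie in a finitely generated subring of $\F$. If $\F=\Qb$, then the tuple of its coefficients of degree at most $n$ has height
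$$O\bigl((n+1)(h(P)+1)\bigr),$$
where the implied constant depends only on $r$ and the total degree of $P$.
\end{lemma}

\begin{proof}
The series $P_Y(U,f)$ divides the discriminant, so it equals $cU^\beta$ plus terms of higher degree, where $c\ne0$ and $|\beta|$ is bounded. Let $q$ be the part of $f$ of degree at most $|\beta|$, and put $z=(f-q)/U^\beta$. Then $z=\sum_{n\ge1}z_n$, where $z_n$ is a homogeneous Laurent polynomial of degree $n$.

The polynomial $P_Y(U,q)$ also equals $cU^\beta$ plus terms of higher degree, and $P(U,q)$ has order at least $2|\beta|+1$. Expanding $P(U,q+U^\beta z)=0$ and dividing by $cU^{2\beta}$, we obtain
\begin{equation}\label{eq:z}
z=g_0+g_1z+\sum_{j\ge2}g_jz^j.
\end{equation}
Here the $g_j$ are Laurent polynomials with boundedly many terms in total. All these terms have non-negative degree, and those of $g_0$ and $g_1$ have positive degree.

By induction, each coefficient of $z_n$ is a polynomial of degree at most $2n-1$ in the coefficients of the $g_j$, with non-negative integer coefficients. This proves the first claim. The sum of these integer coefficients is $e^{O(n)}$. Indeed, if we replace all coefficients of the $g_j$ by $1$ and all $U_i$ by one variable, then~\eqref{eq:z} has a convergent solution by the implicit function theorem.

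It remains to show that $h(q)\ll h(P)+1$, since then the same bound holds for the $g_j$. Order the monomials by degree and then lexicographically. Let $aU^\nu$ be a term of $f$, and let $q'$ be the sum of the earlier terms. The coefficient of the lowest monomial in $U$ of $P(U,q'+ZU^\nu)$ is a non-zero polynomial in $Z$ which vanishes at $a$. Hence $h(a)\ll h(P)+h(q')+1$ for $|\nu|\le|\beta|$. Boundedly many such steps give the required estimate.
\end{proof}

\subsection{Non-vanishing at powers of $\lambda$}
Until the end of Section~\ref{sec:cover}, we fix $\lambda\in\Qb^*$ which is not a root of unity, so that $h(\lambda)>0$. We also fix a compatible system of its rational powers. We work with sequences indexed by $\tau\to\infty$, and we usually omit $\tau$.

A sequence $k\in\Q^r$, $r\ge1$, \emph{has scale} $\kappa$ if $\kappa\to\infty$ and $k/\kappa$ tends to a vector whose coordinates are positive and linearly independent over $\Q$.

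\begin{lemma}\label{lem:nonvan}
Let $k$ have scale $\kappa$, and let $C\ge1$. There is $c>0$ such that for all large $\tau$, every non-zero $F\in\Qb[U]$ with $\deg F\le C$ and $F(\lambda^k)=0$ satisfies $h(F)\ge c\kappa$.
\end{lemma}

\begin{proof}
For large $\tau$, the numbers $k\cdot\nu$ with $\nu\in\N^r$, $|\nu|\le C$, differ from each other by at least $c_1\kappa$, where $c_1>0$ is fixed. Let $aU^\nu$ be the term of $F$ with the least $k\cdot\nu$. If $|\lambda|_v<1$, then $F(\lambda^k)=0$ gives
$$\log|a|_v\le\log|F|_v+c_1\kappa\log|\lambda|_v+O(1),$$
where the last term occurs only at archimedean places. At all other places, $|a|_v\le|F|_v$. The product formula now gives $c_1\kappa h(\lambda)\le h(F)+O(1)$.
\end{proof}

\section{Degrees in towers of number fields}

\subsection{Towers}
\begin{definition}
A \emph{tower} of length $s\ge0$ consists of a fixed number field $L_0$ containing $\lambda$ and, for $i=1,\ldots,s$, a \emph{level} made of the following data, which depend on $\tau$.
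\begin{itemize}
\item[(a)] A vector $k_i\in\Q^{r_i}$ of scale $\kappa_i$ such that $u_i=\lambda^{k_i}\in L_0^{r_i}$. For $i>1$ we require $\kappa_{i-1}=o(\kappa_i)$.
\item[(b)] An absolutely irreducible quasi-ordinary polynomial $P_i\in L_{i-1}[U_i][Y_i]$, where $U_i$ is a block of $r_i$ variables. It has bounded total degree, degree $e_i$ in $Y_i$ and height $o(\kappa_i)$, and all its roots lie in $L_{i-1}[[U_i]]$.
\item[(c)] A root $\theta_i$ of $P_i(u_i,Y_i)$, and the field $L_i=L_{i-1}(\theta_i)$.
\end{itemize}
The integers $r_i$ and $e_i$ do not depend on $\tau$.
\end{definition}

Clearly $[L_s:L_0]\le e_1\cdots e_s$. Our main technical tool is that equality holds.

\begin{prop}\label{prop:tower}
In any tower, $[L_s:L_0]=e_1\cdots e_s$ for all large $\tau$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Choice of parameters}
Put $E=e_1\cdots e_s$ and $r=r_1+\cdots+r_s$. Suppose that $[L_s:L_0]=\Delta<E$ along a subsequence. Let $s_0$ be the number of places of $L_0$ with $|\lambda|_v<1$. Fix $0<\delta<1$ and an integer $M\ge2$ such that
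\begin{equation}\label{eq:M}
2s_0\Delta^M(1+\delta)^{rM}<E^M.
\end{equation}
We then choose, in this order, a small $\varepsilon>0$, a much smaller $\eta>0$, large and widely spaced indices $\tau_1<\cdots<\tau_M$ from the subsequence, and a very large number $N$. The implied constants below depend only on the tower, $\delta$ and $M$.

List the levels at $\tau_1,\ldots,\tau_M$ in their natural order, and number them by $b=1,\ldots,J$, where $J=sM$. Each level has its own variables $U_b,Y_b$. We choose the indices so that
\begin{equation}\label{eq:eta}
h(P_b)+1\le\eta\kappa_b,\qquad\kappa_b\le\eta\kappa_{b+1}.
\end{equation}
In particular, $1/\kappa_1\le\eta$. We write $k$, $u$, $U$ and $Y$ for the concatenations of the $k_b$, $u_b$, $U_b$ and $Y_b$. Note that
$$|\nu_b|\kappa_b\ll k_b\cdot\nu_b\ll|\nu_b|\kappa_b$$
for vectors $\nu_b$ with non-negative coordinates.

Let $\Omega$ be the compositum of the $M$ fields $L_s(\tau_j)$, and let $S$ be the set of its places with $|\lambda|_v<1$. Then
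\begin{equation}\label{eq:S}
\#S\le s_0\Delta^M,\qquad\sum_{v\in S}w_v\le s_0,
\end{equation}
and $-\log|\lambda|_v$ is bounded below by a positive constant on $S$.

The coefficient $a_\nu$ of $U_b^\nu$ in a root of $P_b$ has degree at most $E[L_0:\Q]$ over $\Q$. So Lemma~\ref{lem:Eis} and~\eqref{eq:eta} give, at every place $v$,
\begin{equation}\label{eq:local}
\log^+|a_\nu|_v\ll\eta(k_b\cdot\nu+\kappa_b).
\end{equation}
Hence for $v\in S$ all roots of $P_b$ converge $v$-adically in a neighbourhood of $u_b$. Their values at $u_b$ are the roots of $P_b(u_b,Y_b)$. We can therefore choose a root $f_{b,v}\in\Omega[[U_b]]$ of $P_b$ with
\begin{equation}\label{eq:branch}
f_{b,v}(u_b)=\theta_b\quad\text{in }\Omega_v.
\end{equation}

\subsection{The auxiliary polynomial}
We look for a non-zero polynomial
$$A(U,Y)=\sum_{k\cdot\nu\le N}\ \sum_{0\le j_b<e_b}A_{\nu,j}U^\nu Y^j$$
over $\Omega$ such that for each $v\in S$ the series
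$$A_v(U)=A(U,f_{1,v},\ldots,f_{J,v})\in\Omega[[U]]$$
contains no monomial $U^\nu$ with $k\cdot\nu\le(1+\delta)N$.

The number of $\nu\in\N^{rM}$ with $k\cdot\nu\le N$ is asymptotic to a positive multiple of $N^{rM}$, and there are $E^M$ vectors $j$. By~\eqref{eq:M} and~\eqref{eq:S}, for large $N$ there are at least twice as many unknowns as equations.

The equations involve only the coefficients of degree $O(N/\kappa_b)$ of the roots of $P_b$. By Lemma~\ref{lem:Eis} and~\eqref{eq:eta}, these form a tuple of height $O(\eta N)$. The coefficients of the equations are sums of $N^{O(1)}$ products of boundedly many of them. Since $\Omega$ does not depend on $N$, Lemma~\ref{lem:Siegel} gives a solution with
\begin{equation}\label{eq:hA}
h(A)\ll\eta N.
\end{equation}

\subsection{A non-zero Taylor coefficient}
The polynomials $P_b$ are absolutely irreducible and involve disjoint sets of variables. So $\Omega[U,Y]/(P_1,\ldots,P_J)$ is a domain. It is free over $\Omega[U]$, with basis the $E^M$ monomials $Y^j$. Hence the norm $\Psi\in\Omega[U]$ of $A$ is non-zero.

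Writing the norm as a determinant, we see that $h(\Psi)\ll\eta N$ and that $\Psi$ has degree at most $d_b=\lceil C_1N/\kappa_b\rceil$ in $U_b$, where $C_1\ll1$. Also $d_b/d_{b+1}\gg1/\eta$ and $d_1+\cdots+d_J\ll\eta N$.

If Lemma~\ref{lem:product} applied to $\Psi$ at $u$, it would give a non-zero polynomial $F$ with $F(u_b)=0$, $\deg F\le C(\varepsilon)$ and $h(F)\ll C(\varepsilon)\eta\kappa_b$. This contradicts Lemma~\ref{lem:nonvan} when $\eta$ is small and $\tau_1$ is large. Therefore $\partial^\mu\Psi(u)\ne0$ for some $\mu$ with $\sum|\mu_b|/d_b\le\varepsilon$.

By Lemma~\ref{lem:nonvan} again, the discriminant of $P_b$ does not vanish at $u_b$. Substitute $U=u(1+W)$, coordinate by coordinate. Then $P_b(u_b(1+W_b),Y_b)$ splits over $\Qb[[W_b]]$, and it has a unique root $\vartheta_b\in\Omega[[W_b]]$ with constant term $\theta_b$. The series
$$A(u(1+W),\vartheta_1,\ldots,\vartheta_J)$$
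divides $\Psi(u(1+W))$ in $\Qb[[W]]$, because the norm is the product over all choices of roots. So this series has a coefficient $\gamma\in\Omega^*$ at some monomial $W^\mu$ with $\sum|\mu_b|/d_b\le\varepsilon$, and thus with
$$\sum_{b=1}^J|\mu_b|\kappa_b\ll\varepsilon N.$$

Let $\Theta$ be the tuple of the coefficients of degree at most $|\mu_b|$ of $\vartheta_b$, for all $b$. The polynomial $P_b(u_b(1+W_b),Y_b)$ is quasi-ordinary, of bounded degree and of height $O(\kappa_b)$. Hence Lemma~\ref{lem:Eis} gives, for large $N$,
\begin{equation}\label{eq:hTheta}
h(\Theta)\ll\sum_{b=1}^J(|\mu_b|+1)\kappa_b\ll\varepsilon N.
\end{equation}

\subsection{Application of the product formula}
For a monomial $U^\nu$ of $A$, we have $|u^\nu|_v\le\max\{1,|\lambda|_v\}^N$. The coefficients of $(1+W)^\nu$ are at most $2^{|\nu|}=e^{O(\eta N)}$. Thus at every place
\begin{equation}\label{eq:trivial}
\log|\gamma|_v\le\log^+|A|_v+O(\log^+|\Theta|_v)+N\log^+|\lambda|_v+O(\eta N),
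\end{equation}
where the last term occurs only at archimedean places.

Now let $v\in S$. By~\eqref{eq:branch} and the uniqueness of $\vartheta_b$, the series $\vartheta_b$ is the Taylor expansion of $f_{b,v}(u_b(1+W_b))$. Writing $A_v=\sum a_{\nu,v}U^\nu$, we obtain in $\Omega_v$
$$\gamma=\sum_{k\cdot\nu>(1+\delta)N}a_{\nu,v}\binom{\nu}{\mu}u^\nu.$$
By~\eqref{eq:local}, and since $N$ is large, each term satisfies
$$\log\left|a_{\nu,v}\binom{\nu}{\mu}u^\nu\right|_v\le\log^+|A|_v+(k\cdot\nu)\bigl(\log|\lambda|_v+O(\eta)\bigr).$$
There are at most $(T+1)^{rM}$ vectors $\nu$ with $k\cdot\nu\le T$. Summing, we get
\begin{equation}\label{eq:small}
\log|\gamma|_v\le\log^+|A|_v+(1+\delta)N\log|\lambda|_v+O(\eta N).
\end{equation}

We use~\eqref{eq:small} on $S$ and~\eqref{eq:trivial} outside $S$. Since
$$-\sum_{v\in S}w_v\log|\lambda|_v=\sum_{v\notin S}w_v\log^+|\lambda|_v=h(\lambda),$$
the product formula, together with~\eqref{eq:S}, \eqref{eq:hA} and~\eqref{eq:hTheta}, gives
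$$0\le-\delta Nh(\lambda)+O((\varepsilon+\eta)N).$$
This is false for small $\varepsilon$ and $\eta$, which proves Proposition~\ref{prop:tower}.

\section{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}

\subsection{Generic sequences}
Let $\cR_m$ be the ring of finite sums $\sum a_\nu X^\nu$ with $\nu\in\Q^m$ and $a_\nu\in\Qb$. It is a union of Laurent polynomial rings, so it is integrally closed. We evaluate at $x=\lambda^k$ by $X^\nu\mapsto\lambda^{\nu\cdot k}$.

A sequence $k\in\Q^m$ is \emph{generic} if it has bounded denominators and $|\nu\cdot k|\to\infty$ for every non-zero $\nu\in\Q^m$. In this case a fixed non-zero element of $\cR_m$ does not vanish at $\lambda^k$ for large $\tau$. Indeed, one of its terms dominates at a place where $|\lambda|_v\ne1$.

\begin{lemma}\label{lem:generic}
Let $k\in\Q^m$ be generic, let $P\in\cR_m[Y]$ be monic with non-zero discriminant, and let $\theta=\theta(\tau)$ be a root of $P(\lambda^k,Y)$. Let $K$ be a number field.
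\begin{itemize}
\item[(i)] Along a subsequence there is a tower with $K\subseteq L_0$ and $\theta\in L_s$, all of whose scales are $O(|k|)$.
\item[(ii)] If $\theta\in K$ for all $\tau$, then $P$ has a root in $\cR_m$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. We may enlarge $K$ at any time. In particular, we may assume that it contains the values at $\lambda^k$ of any fixed finite set of monomials.

\emph{Choice of coordinates.} Put $\kappa=|k|$ and pass to a subsequence on which $k/\kappa$ converges. After a change of basis of $\Q^m$, we have $X=(X',U)$ and $k=(k',k'')$, where $|k'|=o(\kappa)$ and $k''/\kappa$ tends to a vector $\omega$ with $r\ge1$ coordinates which are linearly independent over $\Q$. The sequence $k'\in\Q^{m-r}$ is generic. Put $x'=\lambda^{k'}$ and $u=\lambda^{k''}$.

Multiplying the roots of $P$ by a monomial in $U$, we may assume that every exponent $\nu$ of $U$ in the non-leading coefficients of $P$ satisfies $\omega\cdot\nu>0$. Let $\nu_0$ be the exponent of $U$ in the discriminant with the least $\omega\cdot\nu_0$. Consider the exponents in the non-leading coefficients of $P$, together with the differences $\nu-\nu_0$ for the other exponents $\nu$ in the discriminant. They form a finite subset of the open half-space $\omega\cdot\nu>0$.

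Such a set lies in the monoid generated by a basis of $\Q^r$ belonging to the same half-space. To see this, project the set radially to the hyperplane $\omega\cdot\nu=1$ and enclose it in the interior of a simplex there. Then move the vertices slightly to rational points, and divide them by a suitable integer.

In this basis, $k''$ has scale $\kappa$ and $P\in\cR_{m-r}[U][Y]$ is quasi-ordinary over the algebraic closure $\F$ of the fraction field of $\cR_{m-r}$. By the Abhyankar--Jung theorem, after replacing $U$ by one of its roots, we have
$$P=\prod_j(Y-f_j),\qquad f_j\in\F[[U]].$$

\emph{Proof of~\textup{(i)}.} Choose a ring $\cO=K[X'^{\pm1/D}]$ which contains the coefficients of $P$. By Lemma~\ref{lem:Eis}, the coefficients of all the $f_j$ lie in a ring
$$\cB=\cO[1/a][Z]\subseteq\F,$$
where $0\ne a\in\cO$ and $Z$ is integral over $\cO$. Let $P'\in\cO[Y]$ be the minimal polynomial of $Z$, and let $\theta'$ be any root of $P'(x',Y)$. By induction there is a tower, say of length $s-1$, with $K\subseteq L_0$, with $\theta'\in L_{s-1}$ and with scales $O(|k'|)=o(\kappa)$.

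For large $\tau$ we have $a(x')\ne0$. So $X'\mapsto x'$, $Z\mapsto\theta'$ defines a homomorphism $\cB\to L_{s-1}$, which we denote by a bar. The polynomial $\overline P=\prod(Y-\overline f_j)$ is quasi-ordinary for large $\tau$, and it has bounded degree and height $O(|k'|+1)=o(\kappa)$.

Let $P_s$ be a monic absolutely irreducible factor of $\overline P$ which vanishes at $(u,\theta)$. It is a product of some of the $Y-\overline f_j$, so it is defined over $L_{s-1}$, and its degree is constant along a subsequence. Adding the level $(k'',P_s,\theta)$ proves~(i).

\emph{Proof of~\textup{(ii)}.} Now $L_s=L_{s-1}$, so Proposition~\ref{prop:tower} gives $e_s=1$. Thus $P_s=Y-\overline f$, where along a subsequence $f$ is one fixed $f_j$. So $\overline f$ is a polynomial of bounded degree and height $o(\kappa)$, with $\overline f(u)=\theta\in L_0$. For $\sigma\in\operatorname{Gal}(\Qb/L_0)$, the polynomial $\overline f-\sigma(\overline f)$ vanishes at $u$. By Lemma~\ref{lem:nonvan} it is zero, and therefore $\overline f\in L_0[U]$ for large $\tau$.

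Let $c\ne0$ be a coefficient of $f$. For some $n$, the element $a^nc$ is integral over $\cO$. Let $P_c\in\cO[Y]$ be its minimal polynomial. Since $P_c(X',0)\ne0$, we have $\overline c\ne0$ for large $\tau$. As $\overline f$ has bounded degree, this shows that $f$ is a polynomial in $U$.

Moreover, $P_c(x',Y)$ has the root $a(x')^n\overline c\in L_0$. By induction, $P_c$ has a root in $\cR_{m-r}$. This ring is stable under the automorphisms of $\F$ over $\cO$, so $a^nc\in\cR_{m-r}$. Hence $f$ lies in the fraction field of $\cR_m$. Being a root of $P$, it lies in $\cR_m$.
\end{proof}

\subsection{Induction}
We prove Theorem~\ref{thm:cover} by induction on $m$ and then on the degree of $P$ in $Y$. It is clear if either of them is zero. We may assume that $P$ is squarefree.

Suppose that the vectors $k$ occurring in solutions lie in finitely many hyperplanes $\nu\cdot k=c$, with $0\ne\nu\in\Z^m$ and $c\in\Z$. Then we parametrise the integer points of each hyperplane by $\Z^{m-1}$ and apply the induction hypothesis.

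Otherwise, enumerating all such hyperplanes, we find a sequence of solutions which meets each of them only finitely often. This sequence is generic. By Lemma~\ref{lem:generic}(ii), for some $D\ge1$ the polynomial $P(T_1^D,\ldots,T_m^D,Y)$ has a root $R\in\Qb[T_1^{\pm1},\ldots,T_m^{\pm1}]$. Write $k=a+Dt$ with $a\in\{0,\ldots,D-1\}^m$. Then
$$P(\lambda^aT^D,Y)=\bigl(Y-R(\lambda^{a/D}T)\bigr)P_a(T,Y),$$
where $P_a$ is monic of smaller degree and is defined over a finite extension of $K$. The first factor gives one triple. The induction hypothesis applies to the second, and the proof is complete.

\section{Proof of Theorem~\ref{thm:system}}

\subsection{Preliminaries}
A \emph{Presburger set} is a subset of $\Z^d$ defined by a Boolean combination of linear inequalities and congruences with integer coefficients. This class contains the cosets of subgroups and is closed under projections. Every such set is a finite union of \emph{linear sets} $a+\N v_1+\cdots+\N v_r$, see~\cite{GS}.

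We recall two classical results. The first is due to Laurent~\cite{Lau}. The second follows at once from Evertse~\cite[Theorem~1]{Ev84}.

\begin{lemma}\label{lem:Laurent}
Let $\chi_i:\Z^d\to\Qb^*$ be finitely many homomorphisms, and let $c_i\in\Qb$. The solutions of $\sum c_i\chi_i(t)=0$ form a finite union of cosets of subgroups of $\Z^d$.
\end{lemma}

\begin{lemma}\label{lem:Evertse}
Fix a number field, a finite set $S$ of its places containing the archimedean ones, and $d\ge2$. Suppose that $a_1\gamma_1+\cdots+a_d\gamma_d=0$ with $S$-integers $a_i$ and $S$-units $\gamma_i$, and that no proper non-empty subsum vanishes. Then
$$h(\gamma_i/\gamma_j)\ll1+h(a_1,\ldots,a_d).$$
\end{lemma}

The next lemma is of a kind familiar from Sem\"enov's work on the arithmetic of powers.

\begin{lemma}\label{lem:Pres}
Let $R\in\Q[T_1^{\pm1},\ldots,T_r^{\pm1}]$. Each of the conditions $R(p^t)\ge0$ and $R(p^t)\in\Z$ defines a Presburger set of $t\in\Z^r$. If $R(p^t)\in\Z$ for all $t\in\N^r$, then $R$ is a polynomial.
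\end{lemma}

\begin{proof}
For the first claim it is enough to consider sums $\sum_{i=1}^dc_ip^{x_i}$ with $c_i\in\Q^*$ and $x\in\Z^d$. We use induction on $d$. Fix a large constant $C$. On each of the hyperplanes $x_i-x_j=c$ with $i\ne j$ and $|c|\le C$, two terms merge and the induction hypothesis applies.

Off these hyperplanes, the sum has the sign of the term with the largest exponent, and the $p$-adic valuation of the term with the smallest exponent. So it can be an integer only if all $x_i\ge-C'$, for some constant $C'$. In this range, integrality depends only on the residues of the $p^{x_i+C'}$ modulo a fixed integer, and these are eventually periodic.

For the second claim, suppose that a negative power of $T_1$ occurs. Fix $t_2,\ldots,t_r\in\N$ at which the coefficient of the lowest power of $T_1$ does not vanish. Then the $p$-adic valuation of $R(p^t)$ tends to $-\infty$ as $t_1\to\infty$.
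\end{proof}

\subsection{Splitting the equations}
The class of sets in the theorem contains the finite sets, and it is closed under finite unions and under the maps $n\mapsto an+b$ with $a,b\in\N$. So we may restrict $n$ to an infinite progression and reparametrise. We can therefore assume that
$$z_j(n)=\sum_\rho Q_{j\rho}(n)\rho^n,\qquad\rho\ne0,$$
with non-zero polynomials $Q_{j\rho}$, where for each $j$:
\begin{itemize}
\item no quotient of two distinct $\rho$ is a root of unity;
\item each $\rho$ is either an integral power of $\lambda_j$ or multiplicatively independent of $\lambda_j$.
\end{itemize}

Take a solution $(n,k)$ of~\eqref{eq:system} with large $n$. Split the non-zero terms of each equation into minimal vanishing subsums. By Lemma~\ref{lem:Evertse}, the quotient of any two exponentials in one subsum has height $O(\log n)$. On the other hand, $h((\rho/\rho')^n)\gg n$ for $\rho\ne\rho'$, and $h(\rho^n\lambda_j^{-k_i})\gg n$ if $\rho$ and $\lambda_j$ are multiplicatively independent.

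Hence a subsum either contains no term of $z_j(n)$, or contains exactly one, with $\rho=\lambda_j^{b}$ for an integer $b=b_{j\rho}$. In the latter case it reads
\begin{equation}\label{eq:block}
Q_{j\rho}(n)=\sum_{i\in I_{j\rho}}c_{ij}\lambda_j^{\ell_{ij}},
\end{equation}
where $I_{j\rho}\ne\emptyset$ and $\ell_{ij}=k_i-b_{j\rho}n$.

There are finitely many such splittings, so we fix one. Let $\ell$ be the vector of all the $\ell_{ij}$ which occur in it. We now regard $\ell$ as an independent variable. Let $\Pi_0$ be the set of $\ell$ for which no non-empty subsum of a right-hand side of~\eqref{eq:block} vanishes. Let $\Pi$ be the set of pairs $(n,\ell)$, with $\ell\in\Pi_0$, for which there is $k\in\N^m$ such that
\begin{itemize}
\item $\ell_{ij}=k_i-b_{j\rho}n$ for all $j$, $\rho$ and $i\in I_{j\rho}$;
\item all the chosen subsums which contain no term of $z_j(n)$ vanish.
\end{itemize}
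By Lemma~\ref{lem:Laurent}, both $\Pi_0$ and $\Pi$ are Presburger sets. A solution with the chosen splitting gives a point of $\Pi$ satisfying all the equations~\eqref{eq:block}. Conversely, every such point gives a solution of~\eqref{eq:system}.

If $\ell\in\Pi_0$ and~\eqref{eq:block} holds, then no proper non-empty subsum of~\eqref{eq:block} vanishes, since either it or its complement would omit $Q_{j\rho}(n)$. So Lemma~\ref{lem:Evertse} gives $|\ell|\ll\log n$. For such $\ell$ and large $n$, each inequality in the definition of $\Pi$ which involves $n$ has a constant truth value.

We split the large $n$ into progressions $\cA$ on which the congruences defining $\Pi$ do not depend on $n$. On each of them, for $|\ell|\ll\log n$, the condition $(n,\ell)\in\Pi$ becomes $\ell\in\Pi_1$ with a Presburger set $\Pi_1\subseteq\Pi_0$. It remains to describe the set
\begin{equation}\label{eq:last}
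\{n\in\cA:~\text{all the equations~\eqref{eq:block} hold for some }\ell\in\Pi_1\}.
\end{equation}

\subsection{Parametrisation}
If all the $Q_{j\rho}$ are constant, then~\eqref{eq:last} is $\cA$ or is empty. Otherwise, take one equation~\eqref{eq:block} with non-constant $Q_{j\rho}$ and divide it by the leading coefficient. We apply Theorem~\ref{thm:cover} to it, with $\lambda=\lambda_j$ and with one variable for each coordinate of $\ell$. All its solutions $(\ell,n)$ lie in finitely many families
$$\ell=a+Bt,\qquad n=R(\lambda^t).$$

Fix one family, and impose on $t$ the following conditions: $a+Bt\in\Pi_1$; all the equations~\eqref{eq:block} hold with $R(\lambda^t)$ in place of $n$; and $R(\lambda^t)\in\Q$. The last condition says that $R(\lambda^t)$ equals each of its conjugates. So, by Lemma~\ref{lem:Laurent}, these conditions define a Presburger set.

Decomposing this set into linear sets, we find that~\eqref{eq:last} is a finite union of intersections of $\cA$ with sets of the form
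$$\Bigl\{\sum_\nu c_\nu\lambda^{\nu\cdot t}:~t\in\N^r\Bigr\}\subseteq\Q,$$
where the $\nu\in\Z^r$ are distinct and $c_\nu\ne0$.

Let $\sigma\in\operatorname{Gal}(\Qb/\Q)$. By the linear independence of characters of $\N^r$, each character $t\mapsto\sigma(\lambda)^{\nu\cdot t}$ equals some $t\mapsto\lambda^{\nu'\cdot t}$, and $\sigma(c_\nu)=c_{\nu'}$. Since $|\sigma(\lambda)|=|\lambda|>1$, we have $\nu'=\nu$. Thus all the numbers $c_\nu$ and $\lambda^{\nu_i}$ are rational. If no positive power of $\lambda$ is rational, then only $\nu=0$ occurs, which proves the last claim of the theorem.

In general, each $\lambda^{\nu_i}$ is an integral power of $p$ up to sign. After fixing the parities of the $t_i$, our sets become $\{R(p^t):~t\in\N^r\}$ with Laurent polynomials $R$ over $\Q$. Write $\cA=n_0+D\N$. Lemma~\ref{lem:Pres}, applied to $(R-n_0)/D$, shows that the condition $R(p^t)\in\cA$ is Presburger.

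We decompose into linear sets once more. This gives Laurent polynomials $R$ over $\Q$ with $R(p^t)\in\N$ for all $t\in\N^r$. By Lemma~\ref{lem:Pres} they are polynomials, which concludes the proof.

\section{Proofs of Theorem~\ref{thm:DML} and Corollary~\ref{cor:count}}

\subsection{Preliminary transformations}
We follow the strategy of~\cite{CGSZ}, but we keep one equation for each eigenvector of the Frobenius endomorphism. We may assume that $\K$ is algebraically closed.

We use the Mordell--Lang theorem of Hrushovski~\cite{Hru} and Moosa and Scanlon~\cite{MS}, in the form given by Ghioca and Yang~\cite[Theorem~1.10]{GhYa}.

\begin{lemma}\label{lem:ML}
Let $\Gamma\subseteq G(\K)$ be a finitely generated group. Then $V\cap\Gamma$ is a finite union of sets of the form
$$\gamma+\Bigl\{x\in\Gamma\cap G_0:~\pi(x)=\beta_0+\sum_{i=1}^mF^{k_i}(\beta_i)\text{ for some }k\in\N^m\Bigr\}.$$
Here $\gamma\in\Gamma$, $G_0$ is a semiabelian subvariety of $G$, and $\pi:G_0\to H$ is a surjective homomorphism to a semiabelian variety defined over a finite field $\F_q$. The map $F$ is the $q$-th power Frobenius endomorphism of $H$, and $\beta_i\in H(\K)$.
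\end{lemma}

Call a sequence in an abelian group \emph{recurrent} if it satisfies a monic linear recurrence with integer coefficients. This property is preserved by homomorphisms, by adding a constant, and by restriction to an infinite progression. The terms of a recurrent sequence generate a finitely generated group, and in a finite group such a sequence is eventually periodic.

The map $\Phi$ is a group endomorphism $\psi$ followed by a translation, and $\psi$ is integral over $\Z$ (see~\cite{CGSZ}). The points $x_n=\Phi^n(\alpha)$ satisfy $x_{n+1}-x_n=\psi^n(x_1-x_0)$, so they form a recurrent sequence. Let $\Gamma$ be the group which they generate, and fix one of the sets from Lemma~\ref{lem:ML}.

The condition $x_n-\gamma\in G_0$ says that a recurrent sequence in the finitely generated group $\Gamma/(\Gamma\cap G_0)$ vanishes at $n$. By the Skolem--Mahler--Lech theorem for the free part, and periodicity for the torsion part, it defines a finite union of progressions. We restrict to an infinite one and reparametrise. Then $y_n=\pi(x_n-\gamma)-\beta_0$ is recurrent, and we have to describe the set of $n$ with
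\begin{equation}\label{eq:Fset}
y_n=\sum_{i=1}^mF^{k_i}(\beta_i)\qquad\text{for some }k\in\N^m.
\end{equation}

\subsection{Diagonalisation}
On the toric part of $H$, some power $F^c$ acts as multiplication by $q^c$. On the abelian quotient, $F$ has a squarefree monic minimal polynomial $f\in\Z[T]$, all of whose roots have absolute value $q^{1/2}$. So $F$ is annihilated by the squarefree polynomial $(T^c-q^c)f(T)$.

Let $\cM$ be the $\Z[F]$-module generated by the $y_n$ and the $\beta_i$. It is a finitely generated abelian group. If $e\ge1$ annihilates its torsion, then $\cM$ embeds in $(\cM\otimes\Q)\times\cM/e\cM$.

Modulo $e\cM$, the sequences $y_n$ and $F^k(\beta_i)$ are eventually periodic. Split the ranges of $n$ and of each $k_i$ into single values and infinite progressions with a common difference $D$. We can do this so that on each piece the equality in~\eqref{eq:Fset} either always holds modulo $e\cM$ or never does. We discard the pieces of the second kind, and those on which $n$ takes a single value.

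On the remaining pieces we reparametrise, replace $F$ by $F^D$, and move the constant terms to the left. This gives an equation of the shape~\eqref{eq:Fset} in $\cM\otimes\Qb$, where $F$ is diagonalisable. In a basis of eigenvectors it is a system~\eqref{eq:system}, in which all conjugates of $\lambda_j$ have absolute value $q^D$ or all have absolute value $q^{D/2}$. Theorem~\ref{thm:system} now gives the first claim of Theorem~\ref{thm:DML}.

If $G$ is an abelian variety, then $H$ is isogenous to an abelian subvariety of $G$, and the $\lambda_j$ are powers of roots of $f$. If a positive power of a root of $f$ is rational, then Honda--Tate theory shows that $H$ has a supersingular elliptic isogeny factor over $\K$. So the second claim follows from the last part of Theorem~\ref{thm:system}.

\subsection{Counting}
Under the assumptions of Corollary~\ref{cor:count}, the set $\cN$ is a finite union of sets $\{R_j(p^t):~t\in\N^d\}$. Here we have added dummy variables to make $d$ independent of $j$.

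By Lemma~\ref{lem:Pres}, the relation $R_j(p^t)=R_{j'}(p^{t'})$ is Presburger. Hence so is the set of pairs $(j,t)$ which are lexicographically least among those giving the same value. The condition $R_j(p^t)\le p^M$ on $(t,M)$ is also Presburger. Therefore $\#\{n\in\cN:~n\le p^M\}$ is the cardinality of the fibre of a Presburger set over $M$.

Such a function is a quasi-polynomial in $M$ for large $M$, see Woods~\cite{Woo}. Since it is non-decreasing, all its constituent polynomials have the same degree $r$ and the same positive leading coefficient. Choosing $M$ with $p^M\le N<p^{M+1}$, we obtain the result.

\section{Comments}

The proof of Theorem~\ref{thm:DML} uses only that the orbit is a recurrent sequence. So the same conclusion holds, for example, for the set of $n$ with $\Phi_1^n(\alpha_1)+\cdots+\Phi_d^n(\alpha_d)\in V$.

Theorem~\ref{thm:DML} does not extend to all varieties. Gao and Yang~\cite{GaYa} construct a system with return set $\{p^a+p^{p^a}:~a\in\N\}$. Its counting function has order $\log\log N$, which is impossible for a finite union of polynomial $p$-sets.

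We do not claim that every polynomial $p$-set is a return set, and it would be interesting to know exactly which ones are. Our proof is also ineffective, since Proposition~\ref{prop:tower} uses several widely spaced solutions, as in Roth's theorem.

Finally, it is essential that all coordinates in Theorem~\ref{thm:cover} are powers of a single number. This is what makes all the $u_b$ small at the same places in~\eqref{eq:small}. The method does not apply to equations such as $y^2=1+2^a+3^b$.

\end{document}
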